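\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\qE}{\mathbf{E}}
\newcommand{\qP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hxi}{\widehat{\xi}}
\newcommand{\pa}{\partial}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\kp}{\mathsf{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
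\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\title{Interface fluctuation models at all scales\\ beyond the crossover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that weakly asymmetric interface models with a general, possibly non-convex, growth mechanism are close to the KPZ fixed point uniformly over all scales beyond the crossover. In particular, at fixed small asymmetry the height obeys the Tracy--Widom law at all large times, up to an error that vanishes with the asymmetry. The key ingredient is a rigidity statement for the limits of such models. It allows us to pass from each scale to the next without accumulating errors.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

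\section{Introduction}

\subsection{Weak and strong universality of KPZ}

Two different limits are associated with a growing interface in $1+1$ dimensions. Consider the model
\begin{equation}\label{e:model}
\pa_t h=\pa_x^2h+\sqrt\eps\,F(\pa_xh)+\hxi,\qquad x\in\R,
\end{equation}
where $F$ is even and $\hxi$ is a smooth Gaussian field with short range correlations. If $\eps\to0$ and the interface is observed at the \emph{crossover scale}, that is at length $\eps^{-1}$ and time $\eps^{-2}$, then one expects to see the KPZ equation \cite{KPZ}. If instead $\eps$ is fixed and time tends to infinity, one expects to see the KPZ fixed point \cite{MQR}, with Tracy--Widom fluctuations of order $t^{1/3}$. These are the weak and the strong universality conjectures.

The weak conjecture is well understood. On the torus, it was proved for \eqref{e:model} by Hairer and Quastel \cite{HQ} when $F$ is a polynomial, and by Hairer and Xu \cite{HX} for general smooth $F$. Rougher nonlinearities, other smoothing mechanisms and Poisson noise are treated in \cite{KWX}. For variants with an explicit invariant measure, see \cite{GPHQ} and, on the whole line, \cite{Yang}.

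The KPZ equation converges to the fixed point at large times \cite{QS,Virag,Wu}. One therefore reaches the fixed point from \eqref{e:model} by sending first $\eps$ to $0$ and then $\eps^2t$ to infinity. This gives no information on the opposite order of limits, which is the one relevant to a given interface. The approximations by the KPZ equation deteriorate with time, and \eqref{e:model} has no known exact formula or explicit invariant measure that could replace them. For directed polymers with general weights, comparison with a solvable model \cite{KQ,Ransford} reaches the Tracy--Widom law in a window of times bounded by a power of the crossover time.

The aim of this article is to show that for \eqref{e:model} no upper bound on the time is needed, so that the two limits commute.

\subsection{Main result}

Our assumptions are those of \cite{HX}, together with a bound on $F'$.

\begin{assumption}\label{as:F}
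The function $F$ is even and belongs to $\cC^{7+\vartheta}$ for some $\vartheta\in(0,1)$. Its first seven derivatives, and the H\"older seminorm of $F^{(7)}$ on unit intervals, grow at most polynomially. Moreover, $F'$ is bounded.
\end{assumption}

\begin{assumption}\label{as:noise}
We have $\hxi=\rho*\xi$, where $\xi$ is space-time white noise and $\rho\in\cC_c^\infty(\R^2)$ is even in space and has integral $1$.
\end{assumption}

Let $\widehat\Psi$ be the stationary solution to $\pa_t\widehat\Psi=\pa_x^2\widehat\Psi+\pa_x\hxi$, and let
\[
a=\tfrac12\,\E F''(\widehat\Psi)
\]
be the coupling constant of \cite{HQ,HX}. We assume that $a>0$; the case $a<0$ follows by changing the sign of $h$. No convexity is required. Both $F(u)=\sqrt{1+u^2}$ and $F(u)=-\cos u$ are covered.

Write $S_tf$ for the solution to \eqref{e:model} at time $t$ with initial condition $f$, and let $m(t)=\E S_t0(0)$ be the mean height grown from a flat substrate. To a length $L\ge1/\eps$ we associate the time
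\begin{equation}\label{e:T}
T_\eps(L)=\inf\big\{t\ge0:\ \E S_t(x\mapsto x/\sqrt L)(0)-m(t)=a\sqrt L\big\}.
\end{equation}
For the KPZ equation with coupling $a\sqrt\eps$, this would be exactly $L^{3/2}/\sqrt\eps$. We normalise the KPZ fixed point by
\begin{equation}\label{e:FP}
Q^{0,a}_tf(y)=\sup_{x\in\R}\Big(f(x)+\tfrac12\mathcal L(x,0;y,2at)\Big),
\end{equation}
where $\mathcal L$ is the directed landscape \cite{DOV}. We say that continuous functions $f_n$ converge \emph{tamely} to $f$ if they converge locally uniformly and $\sup_{n,x}|f_n(x)|/(1+|x|)<\infty$.

\begin{thm}\label{th:main}
For all sufficiently small $\eps$, the velocity $v_\eps=\lim_{t\to\infty}m(t)/t$ exists and $T_\eps(L)$ is finite for all $L\ge1/\eps$. One has
\begin{equation}\label{e:ratio}
\lim_{\eps\to0}\eps^2T_\eps(1/\eps)=1,\qquad
\lim_{\eps\to0}\ \sup_{L\ge1/\eps}\Big|\frac{T_\eps(4L)}{T_\eps(L)}-8\Big|=0 .
\end{equation}
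Let $\eps_n\to0$, let $L_n$ be any sequence with $\eps_nL_n\to\infty$, and set $T_n=T_{\eps_n}(L_n)$. Suppose that $f_n\to f$ tamely, and let $h_n$ solve \eqref{e:model} with $\eps=\eps_n$ and $h_n(0,x)=\sqrt{L_n}f_n(x/L_n)$. Then
\[
L_n^{-1/2}\big(h_n(T_nt,L_nx)-v_{\eps_n}T_nt\big)\ \longrightarrow\ Q^{0,a}_tf(x)
\]
in law, locally uniformly in $(t,x)\in[0,\infty)\times\R$.
\end{thm}

Since $L_n$ may grow arbitrarily fast, this is a statement about each model with small fixed $\eps$. For the one-point distribution it reads as follows. Let $\chi$ have the GOE Tracy--Widom law.

\begin{cor}\label{co:TW}
Let $h(0,\cdot)=0$ and $\sigma_\eps(t)^2=\var h(t,0)/\var\chi$. For every $\eta>0$ there exists $\eps_0>0$ such that, for every $\eps\le\eps_0$ and all $t\ge\eps^{-2}/\eps_0$,
\[
\sup_{s\in\R}\big|\P\big(h(t,0)\le v_\eps t+s\,\sigma_\eps(t)\big)-\P(\chi\le s)\big|\le\eta
\]
and $(\eps^2t)^{1/3-\eta}\le\sqrt\eps\,\sigma_\eps(t)\le(\eps^2t)^{1/3+\eta}$.
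\end{cor}

\begin{rmk}
This falls short of the strong universality conjecture, which asserts that for fixed $\eps$ the error tends to $0$ as $t\to\infty$. We prove that it stays below $\eta$ for ever. Our argument gives no rate for $\eps_0$ in terms of $\eta$.
\end{rmk}

\begin{rmk}
Along the way, Propositions~\ref{pr:conv} and~\ref{pr:all} also give convergence to the KPZ equation on the whole line, for continuous initial data with at most linear growth.
\end{rmk}

\subsection{Possible generalisations}

\begin{enumerate}
\item \textbf{Exact limits at fixed asymmetry.} The residual error comes from the kernel $K$ in Proposition~\ref{pr:K}, which is constant only up to $O(\eps^{1/4})$. Its fluctuations are governed by the noise near the point where two characteristics meet. To remove the error one would have to show that they average out.

\item \textbf{Assumptions on $F$.} Smoothness beyond $\cC^1$ is used only through the theorem of \cite{HX}, which starts our induction. The bound on $F'$, on the other hand, is used throughout.

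\item \textbf{Other noises.} Gaussianity of $\hxi$ is essential for Proposition~\ref{pr:ibp}. For other noises one would need a substitute for that identity.
\end{enumerate}

\subsection{Notations}

We set $\lambda=\sqrt\eps\sup|F'|$, which is always assumed to be small. We fix $r_0\ge1$ such that $\rho$ is supported in $(-r_0/2,r_0/2)^2$. The covariance $\cR(t,x)=\E\,\hxi(t,x)\hxi(0,0)$ is even in each variable. We write $h_t=h(t,\cdot)$, $T=T_\eps$ and $\|\cdot\|_q$ for the norm of $L^q(\P)$. The exponent $p=1000$ is fixed, and $p'$ is its conjugate. Implicit constants never depend on $\eps$ or on the scale.

The letter $B$ denotes a two-sided Brownian motion with $\E B(x)^2=|x|/2$, independent of $\xi$. With $w(x)=1+|x|$, we let $\cX$ be the space of continuous functions such that $f/w$ vanishes at infinity, normed by $\|f\|_w=\sup|f|/w$. Finally, $Q^{\nu,b}$ denotes the flow of
\begin{equation}\label{e:KPZ}
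\pa_th=\nu\pa_x^2h+b(\pa_xh)^2+\sqrt\nu\,\xi
\end{equation}
if $\nu>0$, and the corresponding fixed point if $\nu=0$.

\subsection{Organisation of the article}

Section~\ref{sec:strategy} describes the strategy. In Section~\ref{sec:ibp} we derive an integration by parts formula that is valid at all times. Section~\ref{sec:prelim} contains the a priori bounds. In Section~\ref{sec:conv} we prove Theorem~\ref{th:main}, assuming a rigidity statement which is established in Section~\ref{sec:rigid}. The known results that we use are collected in the Appendix.

\section{Strategy}\label{sec:strategy}

Any direct comparison of \eqref{e:model} with the KPZ equation makes a small error per unit time, and these errors eventually exceed the fluctuations. We argue instead by induction on the scale, in the spirit of the compactness method of Avellaneda and Lin \cite{AL}. A scale is called \emph{admissible} if two crude bounds hold at it and below it. We show that along any sequence of admissible scales $L\gg1/\eps$, with $\eps\to0$, the limit is \emph{exactly} the fixed point. This makes the next scale admissible. Since only the crude bounds are passed on, errors do not accumulate. The identification of the limit has three steps.

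First, the limit preserves Brownian motion. Gaussian integration by parts expresses the covariance of $\pa_xh_t(x)$ with any observable in terms of pairs of characteristics of the linearised equation. Their contribution vanishes by symmetry once they have met. This idea is due to Gu and Quastel \cite{GQ}, who used it with polymer paths to reprove the invariance of Brownian motion for the KPZ equation. We show that it needs neither the Hopf--Cole transform nor white noise, and that the resulting error is uniform in time.

Second, the limit is local, in the sense that its characteristics have good tails. Such bounds usually rest on convexity, as in \cite{BQS}. We use instead that a tail probability $q$ of the characteristics appears in the covariance of distant height increments. A barrier argument bounds the same covariance by a power of $q$ close to one, with a smaller prefactor. Together these force $q$ to decay quickly.

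Third, these properties determine the limiting semigroup $P_t$. We mix $P_\delta$, for small $\delta$, with the stochastic heat equation of viscosity $\nu$. A version of Evans' adjoint method \cite{Evans} shows that this changes correlations by $O(\sqrt\nu)$, uniformly in $\delta$. For fixed $\nu$, the second order Boltzmann--Gibbs argument of Gon\c calves and Jara \cite{GJ} and the uniqueness of energy solutions \cite{GP} show that the mixture converges to the stochastic Burgers equation as $\delta\to0$. It then remains to send $\nu$ to $0$. Comparing two dynamics through a common invariant measure is the method of Quastel and Sarkar \cite{QS}. The linearised equation is also used in \cite{Gen} to compare stochastic Burgers semigroups.

\section{The linearised equation and integration by parts}\label{sec:ibp}

\subsection{Characteristics}

Since $F$ is Lipschitz, \eqref{e:model} has a unique global solution of at most linear growth for every continuous initial condition of at most linear growth. The difference of two solutions solves a heat equation with a drift bounded by $\lambda$. This has two standard consequences.
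\begin{itemize}
\item[(C1)] Solutions that are ordered initially stay ordered. The same holds in a strip if they are ordered on its parabolic boundary.
\item[(C2)] If $g-f$ is nondecreasing, then so is $S_tg-S_tf$.
\end{itemize}
Given a solution $h$ and $t>0$, the \emph{characteristic} from $x$ is the diffusion
\[
dX^x_r=\sqrt\eps\,F'(\pa_xh)(t-r,X^x_r)\,dr+\sqrt2\,dW_r,\qquad X_0^x=x,
\]
and $\bar X^x=X^x_t$ is its endpoint. We write $\qP$ and $\qE$ for the average over the auxiliary Brownian motion $W$ alone. The first order response to a change of the data and of the noise is
\begin{equation}\label{e:response}
\delta h_t(x)=\qE\Big[\delta h_0(\bar X^x)+\int_0^t\delta\hxi(t-r,X_r^x)\,dr\Big].
\end{equation}
Finite changes obey the same formula with another drift bounded by $\lambda$. Hence $h_t(x)$ is Lipschitz in the Cameron--Martin directions of $(B,\xi)$, it has moments of all orders, and \eqref{e:response} gives its Malliavin derivative.

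\subsection{The formula}

Let $h_0(x)=\iota B(x)+\kappa x$ with $\iota\in\{0,1\}$ and $\kappa\in\R$. For two characteristics driven by independent Brownian motions, set
\[
K(x,y)=\qE\Big[\int_0^t\!\!\int_0^t\pa_x\cR(r-r',X^x_r-X^y_{r'})\,dr\,dr'+\frac\iota4\sgn(\bar X^y-\bar X^x)\Big].
\]
Let $\Phi$ be a smooth function, with polynomially growing derivatives, of finitely many variables $\mu_0(h_0)+\mu_1(h_t)$. Here $\mu_0$ and $\mu_1$ are compactly supported signed measures whose total masses add up to $0$. The gradients of $\Phi$ with respect to $h_0$ and $h_t$ are random measures, denoted by $\nabla_0\Phi$ and $\nabla_t\Phi$.

\begin{prop}\label{pr:ibp}
For every $\varphi\in\cC_c^\infty(\R)$, one has
\begin{align}
\E\Big[\Phi\!\int\varphi\,(\pa_xh_t-\kappa)\Big]&=\E\iint\varphi(x)\Big(K(x,y)\nabla_t\Phi(dy)+\frac\iota4\qE\sgn(y-\bar X^x)\nabla_0\Phi(dy)\Big)dx,\label{e:ibp}\\
\E\Big[\Phi\!\int\varphi\,(\pa_xh_0-\kappa)\Big]&=\frac\iota4\,\E\iint\varphi(x)\Big(\qE\sgn(\bar X^y-x)\nabla_t\Phi(dy)+\sgn(y-x)\nabla_0\Phi(dy)\Big)dx.\label{e:ibp0}
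\end{align}
\end{prop}

\begin{proof}
View $(\sqrt2B',\xi)$ as an isonormal process on $\mathfrak H=L^2(\R)\oplus L^2(\R^2)$. Let $\mathbf D$ be its Malliavin derivative and $\pa$ the spatial derivative on $\mathfrak H$. Since $\Phi$ is unchanged when a constant is added to $h$, the first component of $\mathbf D\Phi$ is
\[
x\mapsto\frac{\iota}{2\sqrt2}\int\Big(\qE\sgn(\bar X^y-x)\nabla_t\Phi(dy)+\sgn(y-x)\nabla_0\Phi(dy)\Big).
\]
Thus \eqref{e:ibp0} is ordinary Gaussian integration by parts.

Let $\Theta=\int\varphi\,(h_t-h_0)$. Translating $(B',\xi)$ in space translates $h_t-h_0$, so $\Theta$ is differentiable in $L^2$ along translations, with derivative $\dot\Theta=-\int\varphi'(h_t-h_0)$. By \eqref{e:response}, the two components of $-\pa\mathbf D\Theta$ are
\[
y\mapsto\frac\iota{\sqrt2}\Big(\int\varphi(x)p^x(y)\,dx-\varphi(y)\Big),\qquad
z\mapsto\int\varphi(x)\,\qE\int_0^t\pa_x\rho\big((t-r,X_r^x)-z\big)\,dr\,dx,
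\]
where $p^x$ is the density of $\bar X^x$. This density is bounded, so $\pa\mathbf D\Theta$ is bounded in $\mathfrak H$. We claim that
\[
\E[\Phi\,\dot\Theta]=-\E\langle\pa\mathbf D\Theta,\mathbf D\Phi\rangle_{\mathfrak H}.
\]
Indeed, if $\theta_k$ and $\phi_k$ are the symmetric chaos kernels of $\Theta$ and $\Phi$, both sides equal $-\sum_kk\,k!\,\langle\pa_1\theta_k,\phi_k\rangle$. The second components produce the first term of $K$. Writing out the first components and adding \eqref{e:ibp0} gives \eqref{e:ibp}.
\end{proof}

\begin{prop}\label{pr:K}
The kernel $K$ is antisymmetric, and $|K|\lesssim1$ uniformly in $t$, $\kappa$ and the realisation of the noise. If $\iota=1$ and $t\ge r_0+1/\lambda$, then for $x<y$, with the same uniformity,
\begin{equation}\label{e:K}
\big|K(x,y)-\tfrac14\big|\lesssim e^{-(y-x)}+\sqrt\lambda\;\qE\exp\big(-\sqrt\lambda\,(\bar X^y-\bar X^x)_+\big).
\end{equation}
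\end{prop}

\begin{proof}
Antisymmetry holds because $\pa_x\cR$ is odd in space and even in time. Let $Z=X^y-X^x$ and let $\tau$ be its first zero. Conditioning at time $r\wedge r'$, the double integral in $K$ can be replaced by $\int_0^tg_r(X_r^x,X_r^y)\,dr$, where
\[
g_r(x',y')=\int_0^{t-r}\Big(\qE\big[\pa_x\cR(s,X_{r+s}-y')\,\big|\,X_r=x'\big]-\qE\big[\pa_x\cR(s,X_{r+s}-x')\,\big|\,X_r=y'\big]\Big)ds .
\]
This function is antisymmetric, and the two characteristics are exchangeable after $\tau$. Therefore
\[
K(x,y)=\qE\int_0^{t\wedge\tau}g_r(X^x_r,X^y_r)\,dr+\frac\iota4\,\qP(\tau>t).
\]
The process $Z$ is twice a Brownian motion plus a drift bounded by $2\lambda\le1$. It\^o's formula for $e^{-Z}$ gives
\begin{equation}\label{e:occ}
\qE\int_0^{t\wedge\tau}e^{-Z_r}\,dr\le\qE e^{-Z_{t\wedge\tau}}\le2\,\qE e^{-(Z_t)_+},
\end{equation}
where we used $\qP(\tau\le t)\le2\qP(Z_t\le0)$. Since $|g_r(x',y')|\lesssim e^{-|x'-y'|}$, this proves that $K$ is bounded.

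Now let $\Gamma=2\int_0^\infty e^{s\pa_x^2}\cR(s,\cdot)\,ds$ and $\psi(z)=\frac12\int_0^z\Gamma$. The function $\Gamma$ is even, has Gaussian tails, and has integral $\iint\cR=1$. Hence $|\psi(z)-\frac14|\lesssim e^{-z}$ for $z\ge0$. Removing the drift shows that, for $r\le t-r_0$,
\[
|g_r(x',y')+\Gamma'(y'-x')|\lesssim\lambda e^{-|x'-y'|}.
\]
As $2\psi''=\Gamma'$, It\^o's formula for $\psi(Z)$ yields
\[
\big|K(x,y)-\psi(y-x)\big|\lesssim\lambda\,\qE\int_0^{t\wedge\tau}e^{-Z_r}dr+\sup_{t-r_0\le r\le t}\qE\big[e^{-Z_r};\tau>r\big].
\]
The first term is controlled by \eqref{e:occ}. For the second one, condition on the past at time $r-1/\lambda$, when $Z$ has some value $z>0$. Then $Z_r$ is within distance $2$ of a Gaussian variable with mean $z$ and variance $4/\lambda$, so the conditional mean of $e^{-|Z_r|}$ is $O(\sqrt\lambda\,e^{-\sqrt\lambda z})$. On the other hand, $Z_t\le z+C$ with conditional probability at least $\frac12$, so $e^{-\sqrt\lambda z}$ is bounded by a multiple of the conditional mean of $e^{-\sqrt\lambda(Z_t)_+}$.
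\end{proof}

\subsection{Spatial regularity}

\begin{lem}\label{le:reg}
Suppose that $h_0-\iota B$ is deterministic and $\kappa$-Lipschitz. Let $q\ge1$, and let $\delta>0$ satisfy $\delta\ge2\kappa$. Then, uniformly in $t,x,y$,
\[
\|h_t(y)-h_t(x)\|_q\lesssim_q\kappa|y-x|+|y-x|^{1/2},\qquad
\Big\|\sup_y\big(|h_t(y)-h_t(x)|-\delta|y-x|\big)\Big\|_q\lesssim_q\delta^{-1}.
\]
If $\kappa\le1$, then $\|h_{t+\tau}(x)-h_t(x)\|_q\lesssim_{q,\tau_0}\tau^{1/4}$ for $\tau\le\tau_0$.
\end{lem}

\begin{proof}
By (C2), the increments of $h_t$ lie between those of the solutions started from $\iota B\pm\kappa x$. For either of these, let $\Delta(y)=h_t(y)-h_t(x)\mp\kappa(y-x)$. Apply \eqref{e:ibp} with $\Phi=\Delta(y)^{2k-1}$ and let $\varphi$ approach the indicator of the interval between $x$ and $y$. Since $K$ is bounded,
\[
\E\Delta(y)^{2k}\lesssim k\,|y-x|\;\E\Delta(y)^{2k-2}.
\]
This proves the first bound. By Kolmogorov's criterion, $M(\ell)=\sup_{|y-x|\le\ell}|\Delta(y)|$ is $O(\sqrt\ell)$ in every $L^q$. We have
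\[
\sup_y\Big(|\Delta(y)|-\frac\delta2|y-x|\Big)\le M(\delta^{-2})+\sum_{k\ge0}\big(M(2^{k+1}\delta^{-2})-2^{k-1}\delta^{-1}\big)_+ ,
\]
and the second bound follows from $(M-z)_+\le M^4/z^3$.

For the last bound, write $\sqrt\eps F(\pa_xh)=\sqrt\eps F(0)+U\pa_xh$ with $|U|\le\lambda$, and represent $h_{t+\tau}(x)$ by the diffusion with drift $U$. It moves by $O(\sqrt\tau)$, and the forcing contributes $O(\tau)$ in $L^q$. We conclude by the second bound with $\delta=\max(2,\tau^{-1/4})$.
\end{proof}

\section{Preliminary bounds}\label{sec:prelim}

\subsection{Admissible scales}

We extend \eqref{e:T} by setting $T(L)=L^2$ for $L<1/\eps$, and we let $V_\ell(x)=|x|/\sqrt\ell$. The \emph{rungs} of $L$ are those numbers $4^{-j}L$, $j\ge0$, that are at least $r_0$. The following definition involves two constants $\eta_0$ and $C_0$, which are fixed in Propositions~\ref{pr:moments} and~\ref{pr:all} respectively.

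\begin{defn}
A scale $L\ge r_0$ is admissible if each of its rungs $\ell$ has the following two properties.
\begin{itemize}
\item[\rm(A1)] One has $7\le T(\ell)/T(\ell/4)\le17$, and this ratio is at most $9$ if $\eps\ell\ge4$.
\item[\rm(A2)] There is $c\in\R$ such that $\P\big(|S_{T(\ell)}(\pm V_\ell)(0)-c|>C_0\sqrt\ell\big)\le\eta_0$ for both signs.
\end{itemize}
\end{defn}

The rescaled and centred solution at scale $L$ is
\[
\sS_tf(x)=L^{-1/2}\Big(S_{tT(L)}\big(\sqrt Lf(\cdot/L)\big)(Lx)-m(tT(L))\Big).
\]
The law of $B$ is invariant under this rescaling. The identities \eqref{e:ibp} and \eqref{e:ibp0} keep their form, with $K(Lx,Ly)$ in place of $K(x,y)$.

\subsection{Moments and tightness}

\begin{prop}\label{pr:moments}
There exists $\eta_0>0$ such that the following holds for every $C_0$, with constants depending on $C_0$. If $L$ is admissible, then
\begin{equation}\label{e:additive}
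|m(s+t)-m(s)-m(t)|\lesssim\sqrt L\qquad\text{for } s\ge0,\ t\le T(L).
\end{equation}
If moreover $f$ is $\Lambda$-Lipschitz and $L$ is large enough depending on $\Lambda$, then $\sh=\sS(\iota B+f)$ satisfies
\begin{equation}\label{e:holder}
\|\sh(t,x)-\sh(s,y)\|_p\lesssim_\Lambda|t-s|^{1/5}+|x-y|^{1/2}\qquad\text{for }|t-s|,|x-y|\le1 .
\end{equation}
\end{prop}

\begin{proof}
For a rung $\ell$, set
\[
Y_\ell=\ell^{-1/2}\max_\pm\big|S_{T(\ell)}(\pm V_\ell)(0)-m(T(\ell))\big|,
\]
and let $y_*<\infty$ be the maximum of $\|Y_\ell\|_p$ over all rungs. We first bound $y_*$.

Let $Y'$ be defined like $Y_\ell$, with the constant $c$ of (A2) in place of $m(T(\ell))$. By (C1), $|m(T(\ell))-c|\le\sqrt\ell\,\E Y'$. By (A2), $\E Y'\le C_0+\sqrt{2\eta_0}\,(y_*+\E Y')$. For $\eta_0\le\frac18$ this gives
\begin{equation}\label{e:L1}
\E Y_\ell\le2\,\E Y'\le4C_0+6\sqrt{\eta_0}\,y_* .
\end{equation}
Suppose now that $h_0-\iota B$ is $(2\sqrt\ell)^{-1}$-Lipschitz. By Lemma~\ref{le:reg}, $|h_s(x+\cdot)-h_s(x)|\le\sqrt\ell A+V_\ell$ with $\|A\|_p\lesssim1$. Thus (C1) implies
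\begin{equation}\label{e:step}
\big|h_{s+T(\ell)}(x)-h_s(x)-m(T(\ell))\big|\le\sqrt\ell\,(A+\tilde Y_\ell),
\end{equation}
where $\tilde Y_\ell$ is a copy of $Y_\ell$ depending only on $\hxi$ in $[s,s+T(\ell)]\times\R$. By (A1), any time $\tau\le17T(\ell)$ splits into at most $17$ steps at each rung up to $\ell$, and a remainder of bounded length covered by Lemma~\ref{le:reg}. Hence
\begin{equation}\label{e:greedy}
\|h_{s+\tau}(x)-h_s(x)-c_\ell(\tau)\|_p\lesssim(1+y_*)\sqrt\ell ,
\end{equation}
where the number $c_\ell(\tau)$ does not depend on $s$, $x$ or $h_0$.

Let $j\ge1$ and suppose that $\ell'=4^j\ell$ is also a rung. Split $T(\ell')$ into at most $17^j$ steps of length $T(\ell)$ and a remainder. Apply \eqref{e:step} and \eqref{e:greedy} to the initial conditions $\pm V_{\ell'}$ and $0$, the latter to identify the centring. The variables $\tilde Y_\ell$ of the even steps are independent, as are those of the odd steps. Rosenthal's inequality for nonnegative variables therefore gives
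\[
\|Y_{\ell'}\|_p\le C\,2^{-j}\Big(17^j(1+\E Y_\ell)+17^{j/p}y_*\Big),
\]
with $C$ independent of $j$, $\eta_0$ and $C_0$. In view of \eqref{e:L1}, we can choose first $j$ and then $\eta_0$ so that the right hand side is at most $C'(1+C_0)+y_*/2$. The lowest $j$ rungs involve bounded times and are covered by Lemma~\ref{le:reg}. Hence $y_*\lesssim1$.

Taking expectations in \eqref{e:greedy} with $h_0=0$ shows that $c_\ell(\tau)=m(s+\tau)-m(s)+O(\sqrt\ell)$ for all $s$. This proves \eqref{e:additive}.

The spatial part of \eqref{e:holder} is Lemma~\ref{le:reg}. For the temporal part we may assume that $|t-s|$ is small depending on $\Lambda$. Let $\ell=4^{-k}L$ be the smallest rung with $T(\ell)\ge|t-s|T(L)$. If it is not the lowest one, then $|t-s|\ge17^{-k-1}$, and \eqref{e:greedy} gives the bound $2^{-k}\lesssim|t-s|^{1/5}$. Otherwise we use the last bound of Lemma~\ref{le:reg} and $T(L)^{1/5}\lesssim\sqrt L$.
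\end{proof}

By Kolmogorov's criterion, the fields $\sh$ are tight, and for each $t_0$
\begin{equation}\label{e:sup}
\sup_x\Big\|\sup_{t\le t_0}|\sh(t,x)-\sh(0,x)|\Big\|_p\lesssim_{\Lambda,t_0}1 .
\end{equation}

\subsection{Localisation of the characteristics}

In this subsection $L\ge1/\eps$ is admissible and all variables are rescaled. We fix $t\le t_0$ with $tT(L)\ge r_0+1/\lambda$, and allow constants to depend on $t_0$. For $\sh=\sS B$, set
\[
J=\sh_t-\sh_0,\qquad\mathcal K(y)=\cov\big(J(0),J(y)\big),\qquad q(R)=\E\,\qP(|\bar X^0|>R).
\]
For $R\ge4$ we introduce the barriers
\[
\sh^\pm=\sS(B\pm\phi_R),\qquad\phi_R(x)=\sqrt R\,\min\big(1,(2|x|/R-1)_+\big).
\]

\begin{lem}\label{le:barrier}
For $|y|\le R/4$ one has
\begin{equation}\label{e:gap}
\|\sh^+_t(y)-\sh^-_t(y)\|_{p'}\lesssim\sqrt R\,q(R/4)^{1-2/p}.
\end{equation}
Let $\tilde\sh$ have the law of $\sS(B+f)$ for some $1$-Lipschitz $f$. Suppose that for $|x|\le R$ it is driven by the same noise as $\sh$ and satisfies $|\tilde\sh_0-B|\le\eta$. Then, outside an event of probability $O(R^{-p/2})$,
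\[
\sh^--\eta\le\tilde\sh\le\sh^++\eta\qquad\text{on }[0,t]\times[-R,R].
\]
\end{lem}

\begin{proof}
By \eqref{e:response}, $\sh_t^+(y)-\sh_t^-(y)\le\sqrt R\int_{-1}^1\qP^s(|\bar X^y-y|>R/4)\,ds$, where $\qP^s$ refers to the initial condition $B+s\phi_R$. Since $\int(\phi_R')^2=4$, the law of $B+s\phi_R$ has a density with respect to that of $B$ which is bounded in $L^p$. By H\"older's inequality, the integrand has mean $O(q(R/4)^{1/p'})$. As it takes values in $[0,1]$ and $(1/p')^2\ge1-2/p$, we obtain \eqref{e:gap}.

For the second claim, note that $\phi_R(\pm R)=\sqrt R$. By \eqref{e:sup}, outside an event of probability $O(R^{-p/2})$, none of $\sh^+$, $\sh^-$ and $\tilde\sh$ moves by more than $\sqrt R/2$ at the points $\pm R$. We can then apply (C1) in the strip.
\end{proof}

\begin{prop}\label{pr:tails}
If $\eps$ is small enough, then $q(R)\lesssim R^{-100}$ and $|\mathcal K(R)|\lesssim R^{-1}$ for all $R\ge1$.
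\end{prop}

\begin{proof}
Subtract \eqref{e:ibp0} from \eqref{e:ibp}, with $\Phi=J(y)$. Since $J$ is stationary, this shows that for $y>0$
\[
-\mathcal K'(y)=\E\big[K(0,Ly)-\tfrac14\big]+\tfrac12q(y).
\]
Let $y\in[3R,4R]$. Then $\bar X^y-\bar X^0\ge R$ unless one of the two characteristics moves by more than $R$. Since $\sqrt\lambda L\ge1$, \eqref{e:K} bounds the first term on the right by $C_1(\sqrt\lambda\,q(R)+e^{-R})$, where $C_1$ does not depend on $t_0$. Integrating over $y$,
\begin{equation}\label{e:lower}
\tfrac12q(4R)\le R^{-1}\big(|\mathcal K(3R)|+|\mathcal K(4R)|\big)+C_1\big(\sqrt\lambda\,q(R)+e^{-R}\big).
\end{equation}

We now bound $\mathcal K(y)$ for $y\ge3R$. Let $\tilde J(0)$ be obtained from $J(0)$ by resampling $\xi$ and $B'$ at distance more than $3R/2$ from $0$. Define $\tilde J(y)$ in the same way around $y$, with an independent resampling. These two variables are independent. By Lemma~\ref{le:barrier} with $\eta=0$, and H\"older's inequality on the exceptional event,
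\begin{equation}\label{e:upper}
|\mathcal K(y)|\lesssim\|J(0)\|_p\,\|J(0)-\tilde J(0)\|_{p'}\lesssim\sqrt R\,q(R/4)^{1-2/p}+R^{1-p/2}.
\end{equation}
Combining \eqref{e:lower} and \eqref{e:upper},
\[
q(4R)\le CR^{-1/2}q(R/4)^{1-2/p}+2C_1\sqrt\lambda\,q(R)+CR^{-p/2}.
\]
Suppose that $q(r)\le Mr^{-100}$ for $r\le R$, with $M\ge1$. Since $200/p<\frac12$, the first and the last term are each at most $\frac13M(4R)^{-100}$ once $R\ge R_1$, where $R_1$ does not depend on $M$. The same is true of the middle term if $\lambda$ is small. The bound on $q$ follows by induction with $M=(4R_1)^{100}$, and the bound on $\mathcal K$ follows from \eqref{e:upper}.
\end{proof}

\section{The main convergence theorem}\label{sec:conv}

In this section we assume Theorem~\ref{th:rigid} and deduce Theorem~\ref{th:main}. We call $(\eps_n,L_n)$ an \emph{admissible sequence} if $\eps_n\to0$, $L_n\to\infty$, and $L_n$ is admissible for $\eps_n$. We then write $T_n=T_{\eps_n}(L_n)$, and $\sS^n$ for the rescaled flow. For $Q=Q^{\nu,b}$, we write $\sS^n\to Q$ if
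\[
\sS^nf_n\to Qf-\mu,\qquad\mu(t)=\E Q_t0(0),
\]
in law in $\cC(\R_+\times\R)$ whenever $f_n\to f$ tamely. The properties (Q1)--(Q4) of the limiting flows are listed in the Appendix.

\subsection{Changing the initial condition}

We will first obtain convergence for periodic or for Brownian data. The following lemma transfers it to general data on the line.

\begin{lem}\label{le:squeeze}
Consider an admissible sequence and $Q=Q^{\nu,b}$. Suppose that for all $R,\eta>0$ and every finite set of functions $g\in\cC_c^\infty(\R)$, there are continuous deterministic functions $d_n(t)$ with $d_n(0)=0$, and for each $g$ random fields $\sg^n$, such that:
\begin{enumerate}
\item for $|x|\le R$, the field $\sg^n$ solves the same equation as $\sS^n$, and $|\sg^n_0-g|\le\eta$;
\item for large $n$, the law of $\sg^n+d_n$ in $\cC([0,R]\times[-R,R])$ is within Prokhorov distance $\eta$ of that of $Qg$.
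\end{enumerate}
Then $\sS^n\to Q$.
\end{lem}

\begin{proof}
Fix $t_0$, and first let $f_n=f$ be Lipschitz. For large $R$, let $\eta=1/R$ and choose $g_\pm\in\cC_c^\infty$ within $\eta$ of $f\pm(2\eta+(|x|-R/2)_+)$ on $[-R,R]$, with Lipschitz constants bounded in $R$. Then $g_\pm\to f$ tamely as $R\to\infty$. Couple the corresponding fields $\sg^n_\pm$ with $\sS^nf$ through the noise.

Let $t_n$ be the first time at which $|d_n|=R/8$, or $t_0$ if that comes earlier. Up to time $t_0$, the displacements of $\sS^nf$ and of $Qg_\pm$ at the points $\pm R$ are tight uniformly in $R$. This follows from \eqref{e:sup} for the former, and from comparison with $Q(\pm C|x|)$ for the latter. The initial gaps at $\pm R$ are at least $R/2$. By (C1), for large $n$ and with probability tending to $1$ as $R\to\infty$,
\begin{equation}\label{e:sandwich}
\sg^n_-+d_n\le\sS^nf+d_n\le\sg^n_++d_n\qquad\text{on }[0,t_n]\times[-R,R].
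\end{equation}
At the point $(t_n,0)$, the two outer terms and $\sS^nf$ are tight uniformly in $R$. So $|d_n(t_n)|$ is bounded uniformly in $R$, which forces $t_n=t_0$ when $R$ is large.

Treat the initial condition $0$ together with $f$, and let $R\to\infty$ slowly with $n$. By (Q1), both outer terms in \eqref{e:sandwich} converge in law to $Qf$. As they are ordered, their difference tends to $0$. Hence $\sS^nf+d_n\to Qf$ and $\sS^n0+d_n\to Q0$. The field $\sS^n0$ is tight, centred and uniformly integrable, so $d_n\to\mu$ uniformly on $[0,t_0]$.

Finally, a general tamely convergent sequence $f_n$ lies, for large $n$, between two Lipschitz functions that are tamely as close to $f$ as we wish. We conclude by (C1) and (Q1).
\end{proof}

\subsection{Convergence along admissible scales}

For $\varrho\in[0,\infty]$, set
\[
\nu_\varrho=\min(1,\varrho^{-1/2}),\qquad b_\varrho=a\min(1,\varrho^{1/2}),\qquad Q^{(\varrho)}=Q^{\nu_\varrho,b_\varrho}.
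\]
For $0<\varrho<\infty$, this is the flow $Q^{1,a}$ observed at length $\varrho$ and time $\min(\varrho^2,\varrho^{3/2})$.

\begin{prop}\label{pr:conv}
Along any admissible sequence with $\eps_nL_n\to\varrho\in[0,\infty]$, one has $\sS^n\to Q^{(\varrho)}$. If $\varrho<\infty$, then also $T_n/L_n^2\to\nu_\varrho$.
\end{prop}

\begin{proof}
We may pass to subsequences. Suppose first that $\varrho<\infty$. By (A1), we can assume that $T_n/L_n^2\to\nu\in(0,\infty)$. We apply Lemma~\ref{le:squeeze}, taking for $\sg^n$ the solution started from $g$ on a torus of length $NL_n$, with $N$ large. Its noise can be chosen to agree with $\hxi$ on the strip. With $\eps'=(NL_n)^{-1}$, the nonlinearity is $\sqrt{\eps'}\,\theta_nF$, where $\theta_n=\sqrt{N\eps_nL_n}$ converges. Theorem~\ref{th:HX} and (Q1) therefore verify the hypotheses of the lemma, and $\sS^n\to Q^{\nu,b}$ with $b=\nu a\sqrt\varrho$.

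Suppose next that $\varrho=\infty$. By Theorem~\ref{th:rigid}, we can assume that $\sS^nB\to Q^{0,b}B+d$. We take $d_n=-d$, and for $\sg^n$ we take $\sS^n(B+g(0))$ conditioned on $\|B+g(0)-g\|_w\le\eta'$. This event has positive probability and is independent of $\xi$. For small $\eta'$, the hypotheses of the lemma hold by (Q1). Hence $\sS^n\to Q^{0,b}$.

If $\eps_nL_n<1$ for all $n$, then $\nu=1$ and we are done. Otherwise we can assume that $T_n$ is given by \eqref{e:T}, which says that $\E\,\sS_1^n(x\mapsto x)(0)=a$. By (Q2) and uniform integrability, the left hand side tends to $b$. Thus $b=a$, which also determines $\nu$.
\end{proof}

\subsection{Induction on the scale}

\begin{prop}\label{pr:all}
One can choose $C_0$ such that, for all sufficiently small $\eps$, every $L\ge r_0$ is admissible. Moreover, \eqref{e:ratio} holds.
\end{prop}

\begin{proof}
By (Q3), the laws of $Q_1^{(\varrho)}(\pm|x|)(0)$ are tight over $\varrho\in[0,\infty]$, up to a centring that depends only on $\varrho$. Choose $C_0$ such that each of them, so centred, gives mass less than $\eta_0/2$ to $\{|\cdot|\ge C_0\}$. For the linear equation, $\ell^{-1/2}S_{\ell^2}(\pm V_\ell)(0)$ is bounded in $L^2$ uniformly in $\ell\ge r_0$. We take $C_0$ large enough for the same bound to hold for these variables as well. On bounded time intervals, \eqref{e:model} converges to the linear equation as $\eps\to0$. Any bounded range of scales is therefore admissible for small $\eps$.

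Now take an admissible sequence with $\eps_nL_n\to\varrho$. We claim that $4L_n$ is admissible for large $n$. If $4\eps_nL_n<1$, then $T(4L_n)/T_n=16$. Otherwise $\varrho\ge\frac14$, and $T(4L_n)/T_n$ is the first time at which $\E\,\sS^n_t(x\mapsto x/2)(0)$ reaches $2a$. By Proposition~\ref{pr:conv} and (Q2), this expectation converges locally uniformly to $b_\varrho t/4$. Hence
\begin{equation}\label{e:next}
T(4L_n)/T_n\to8a/b_\varrho\in[8,16],
\end{equation}
and the limit is $8$ if $\varrho\ge1$. This gives (A1). Rescaling $Q^{(\varrho)}$ by $4$ in space and by the limiting ratio in time produces $Q^{(4\varrho)}$, up to centring. So (A2) follows from Proposition~\ref{pr:conv} and the choice of $C_0$, and the claim is proved.

If the proposition failed, there would be $\eps_n\to0$ and inadmissible scales $L_n'$. Replacing $L_n'$ by its lowest inadmissible rung, we have $L_n'\to\infty$ while $L'_n/4$ is admissible. This contradicts the claim along a subsequence. Now that all scales are admissible, \eqref{e:ratio} follows from \eqref{e:next} and from the last statement of Proposition~\ref{pr:conv}.
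\end{proof}

\subsection{Behaviour of the centring}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Propositions~\ref{pr:conv} and~\ref{pr:all}, it only remains to replace $m(t)$ by $v_\eps t$. Applying \eqref{e:additive} at the scales $4^jL$ and using (A1), we get
\[
|m(s+t)-m(s)-m(t)|\lesssim\sqrt L\,\big(1+t/T(L)\big)^{1/2}\qquad\text{for all }s,t\ge0,\ L\ge r_0 .
\]
Averaging over $s=t,2t,\dots$ shows that $v_\eps$ exists, and that $|m(t)-v_\eps t|$ obeys the same bound. The functions
\[
e_n(t)=L_n^{-1/2}\big(m(tT_n)-v_{\eps_n}tT_n\big)
\]
are therefore $O(\sqrt{1+t})$. Using the same bounds at the scales $4^{-j}L_n$, they are also asymptotically equicontinuous. Let $e$ be a limit point. We have to show that $e=\mu$, where $\mu(t)=\E Q_t^{0,a}0(0)=\mu(1)t^{1/3}$.

The variable $\sS^n_{2t}0(0)+e_n(2t)-2e_n(t)$ is obtained by running a time-shifted copy of $\sS^n$ for time $t$, starting from $\sS^n_t0$. By Lemma~\ref{le:reg} and \eqref{e:holder}, this initial condition lies with high probability between $\sS^n_{t-r_0/T_n}0\pm\eta_nw$, for some $\eta_n\to0$. These two functions are independent of the shifted noise and converge in law in $\cX$ to $Q^{0,a}_t0-\mu(t)$. The variable thus converges in law to $Q^{0,a}_{2t}0(0)-2\mu(t)$, whereas $\sS^n_{2t}0(0)$ converges to $Q^{0,a}_{2t}0(0)-\mu(2t)$. Hence $(e-\mu)(2t)=2(e-\mu)(t)$. Since $e-\mu$ grows sublinearly, it vanishes.
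\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:TW}]
Let $\eps_n\to0$ and $\eps_n^2t_n\to\infty$. Choose $L_n=4^{k_n}/\eps_n$ with $T(L_n)\le t_n<T(4L_n)$. By \eqref{e:ratio}, $k_n\to\infty$ and $\eps_n^2t_n=(8+o(1))^{k_n}$, and we may assume that $t_n/T_n\to t\in[1,8]$. By Theorem~\ref{th:main} and (Q4), $L_n^{-1/2}(h(t_n,0)-v_{\eps_n}t_n)$ converges in law to a positive multiple of $\chi$. The variances converge by \eqref{e:sup}, so that $\sqrt{\eps_n}\,\sigma_{\eps_n}(t_n)\asymp2^{k_n}$. Since the sequences were arbitrary and $\chi$ has no atoms, both claims follow.
\end{proof}

\section{Rigidity of the stationary limit}\label{sec:rigid}

This section uses only Sections~\ref{sec:ibp} and~\ref{sec:prelim} and the Appendix.

\subsection{The statement}

\begin{thm}\label{th:rigid}
Consider an admissible sequence with $\eps_nL_n\to\infty$. Along a subsequence, $\sS^nB$ converges in law in $\cC(\R_+\times\R)$ to $Q^{0,b}B+d$, for some $b\in\R$ and some continuous deterministic function $d(t)$ with $d(0)=0$.
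\end{thm}

By \eqref{e:holder}, we may assume that $\sh^n=\sS^nB$ converges in law to some field $\mathfrak h$. By (A1), we may also assume that for every $j\ge0$
\begin{equation}\label{e:delta}
T(4^{-j}L_n)/T_n\to\delta_j\in[9^{-j},7^{-j}].
\end{equation}
Since $T_n\gtrsim L_n\gg1/\lambda$, the bound \eqref{e:K} and Proposition~\ref{pr:tails} apply at every fixed rescaled time $t>0$ once $n$ is large.

Let $u_t=\pa_x\mathfrak h_t$, and let $\gamma$ be the law of $B'$. A \emph{cylinder function} is a bounded smooth function, with bounded derivatives, of finitely many variables $u(\varphi)$ with $\varphi\in\cC_c^\infty$. For $G\in L^2(\gamma)$, we write $D_xG$ for the weak derivative with respect to $u(x)$. It is defined by
\[
\E\big[G\,\big(2u(\varphi)H-\langle\varphi,DH\rangle\big)\big]=\E\big[H\langle\varphi,DG\rangle\big]
\]
for all cylinder functions $H$ and all $\varphi\in\cC_c^\infty$.

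\subsection{The limiting Markov process}

By \eqref{e:K}, the kernel $K(L_nx,L_ny)$ converges boundedly to $\frac14\sgn(y-x)$. So \eqref{e:ibp} gives $\E[u_t(\varphi)G(u_t)]=\frac12\E\langle\varphi,DG(u_t)\rangle$ for cylinder functions $G$. By Stein's lemma, $u_t$ has law $\gamma$. We define a Markov operator on $L^2(\gamma)$ by $P_tG(u_0)=\E[G(u_t)|u_0]$.

\begin{lem}\label{le:markov}
The process $u$ is a stationary Markov process with semigroup $P_t$.
\end{lem}

\begin{proof}
Fix $t>0$ and a cylinder function $G$. For $M>0$ and $f\in\cX$, let
\[
\Phi_n^\pm(f)=\pm\,\E\sup_{f'\in\cX}\Big(\pm G(\pa_x\sS^n_tf')-M\|f-f'\|_w\Big).
\]
These functions are bounded and $M$-Lipschitz. Along a subsequence, they converge uniformly on compact sets to functions $\Phi^\pm$. Let $\eta=2\sup|G|/M$. By (C1), there is a bounded interval $I$ such that
\[
\E(\Phi_n^+-\Phi_n^-)(B)\lesssim\E\min\Big(1,\int_I\big(\sS^n_t(B+\eta w)-\sS_t^n(B-\eta w)\big)\Big).
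\]
By Lemma~\ref{le:barrier} and Proposition~\ref{pr:tails}, this is $O(\eta R+R^{-1})$ for all large $R$. Hence $\E(\Phi^+-\Phi^-)(B)\to0$ as $M\to\infty$.

Let $s>0$ and $s_n=s-r_0/T_n$. The restriction of $\sh^n$ to $[0,s_n]$ is independent of the noise after time $s$. By Lemma~\ref{le:reg} and \eqref{e:holder}, the profiles $\sh^n_{s_n}$ are tight in $\cX$, and $\|\sh^n_s-\sh^n_{s_n}\|_w\to0$ in probability. Taking $f=\sh^n_{s_n}$ and $f'=\sh^n_s$ in the supremum, with the noise shifted by $s$, and passing to the limit, we obtain
\[
\Phi^-(\mathfrak h_s)\le\E\big[G(u_{s+t})\,\big|\,\mathfrak h_r,\ r\le s\big]\le\Phi^+(\mathfrak h_s).
\]
The same holds for $s=0$, so $P_tG$ also lies between $\Phi^-$ and $\Phi^+$. These two functions are unchanged by adding constants, and $u_s$ has law $\gamma$. Letting $M\to\infty$ shows that the conditional expectation equals $P_tG(u_s)$.
\end{proof}

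We next show that the derivatives of $P_\delta$ and of its adjoint are governed by the same kernel.

\begin{lem}\label{le:kernel}
Fix $\delta>0$. There are Markov kernels $\kp$ and $\widehat\kp$ on $\R$, measurable with respect to $(u_0,u_\delta)$, such that
\begin{equation}\label{e:intertwine}
D(P_\delta^*H)(u_\delta)=\E\big[\kp\,DH(u_0)\,\big|\,u_\delta\big],\qquad
D(P_\delta G)(u_0)=\E\big[\widehat\kp\,DG(u_\delta)\,\big|\,u_0\big]
\end{equation}
for all bounded $H,G$ whose derivatives are uniformly bounded and uniformly Lipschitz in $x$. If $\psi'$ is integrable, then
\begin{equation}\label{e:dual}
\pa_x(\widehat\kp\psi)(dx)=\int\psi'(y)\,\kp(y,dx)\,dy .
\end{equation}
\end{lem}

\begin{proof}
The functions $\sk_n(x,y)=\qP(\bar X^y>x)$ take values in $[0,1]$, decrease in $x$ and increase in $y$. They are therefore tight in $L^1_{\rm loc}$. Take a limit jointly with $\sh^n$, and let $\sk$ be its conditional expectation given $(u_0,u_\delta)$. By Proposition~\ref{pr:tails}, $\sk$ tends to $0$ or $1$ as either variable tends to infinity. So $\kp(y,dx)=-\sk(dx,y)$ and $\widehat\kp(x,dy)=\sk(x,dy)$ are Markov kernels, and \eqref{e:dual} follows by integrating by parts.

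For cylinder functions, the limits of \eqref{e:ibp} and \eqref{e:ibp0} with $\Phi=H(u_0)G(u_\delta)$ are
\begin{align*}
2\,\E[u_\delta(\varphi)HG]&=\E\big[H\langle\varphi,DG\rangle+G\langle\varphi,\kp DH\rangle\big],\\
2\,\E[u_0(\varphi)HG]&=\E\big[G\langle\varphi,DH\rangle+H\langle\varphi,\widehat\kp DG\rangle\big],
\end{align*}
which is \eqref{e:intertwine}.

For general $H$, take a smooth partition of unity $\zeta_i=\zeta(k\cdot-i)$ and let $A_k=(k-1)\sum_{|i|\le k^2}\zeta_i\otimes\zeta_i$. This is a symmetric sub-Markov operator of finite rank and of norm less than $1$. Its second quantisation $\mathbf\Gamma(A_k)$ maps $H$ to a cylinder function $H_k$, with $DH_k=A_k\mathbf\Gamma(A_k)DH$. Then $H_k\to H$ in $L^2(\gamma)$, while $DH_k\to DH$ boundedly and locally uniformly in $x$, in probability. This suffices to pass to the limit. The same argument applies to $G$.
\end{proof}

\subsection{Adding viscosity}

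Let $\mathcal S$ be the generator of $\pa_tu=\pa_x^2u+\pa_x\xi$, and let $O_s=e^{s\mathcal S}$. This process is reversible for $\gamma$, and
\begin{equation}\label{e:OU}
\cE(H,G):=-\langle H,\mathcal SG\rangle=\frac12\,\E\int\pa_xD_xH\;\pa_xD_xG\,dx,\qquad DO_s=e^{s\pa_x^2}O_sD .
\end{equation}
For $\nu\ge0$ and $\delta,\omega>0$, let $z^\nu$ be the stationary Markov process with generator
\begin{equation}\label{e:mix}
\nu\mathcal S+\omega(P_\delta-1).
\end{equation}
It follows the linear dynamics, and jumps according to $P_\delta$ at the times of a Poisson process of rate $\omega$.

\begin{prop}\label{pr:visc}
For cylinder functions $H$ and $G$, uniformly in $\delta$ and $\omega$,
\[
\big|\E H(z_0^\nu)G(z_t^\nu)-\E H(z^0_0)G(z^0_t)\big|\lesssim_{H,G}\sqrt{\nu t}.
\]
\end{prop}

\begin{proof}
Condition on the jump times, which divide $[0,t]$ into intervals of lengths $s_0,\dots,s_N>0$. The correlation becomes
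\[
\mathcal M(\nu)=\langle H,O_{\nu s_0}P_\delta O_{\nu s_1}\cdots P_\delta O_{\nu s_N}G\rangle .
\]
Write $z=z^\nu$, $H_s(z_s)=\E[H(z_0)|z_s]$ and $G_s(z_s)=\E[G(z_t)|z_s]$. The function $\mathcal M$ is continuous, and for $\nu>0$
\begin{equation}\label{e:Mprime}
\mathcal M'(\nu)=-\int_0^t\cE(H_s,G_s)\,ds .
\end{equation}

Attach to each jump its kernels $\kp$ and $\widehat\kp$. Define $\phi_s$ forwards in time from $\phi_0=DH(z_0)$, by solving $\pa_s\phi=\nu\pa_x^2\phi$ between jumps and applying $\kp$ at each jump. Define $\psi_s$ backwards in time from $\psi_t=DG(z_t)$ in the same way, using $\widehat\kp$. By \eqref{e:intertwine}, \eqref{e:OU} and the Markov property, an induction over the jumps gives
\[
DH_s(z_s)=\E[\phi_s|z_s],\qquad DG_s(z_s)=\E[\psi_s|z_s].
\]
Here Lemma~\ref{le:kernel} applies at each jump, because the heat flow makes bounded functions Lipschitz.

Let $\pi_s$ be the positive measure obtained backwards in time from $|\psi_t'|\,dx$, by the heat flow between jumps and by $\pi\mapsto\pi\kp$ at each jump. Its mass is constant and bounded, and $|\psi_s'|\le\pi_s$ by \eqref{e:dual}. Given $z_s$, the functions $\phi_s$ and $\psi_s$ are independent, since they depend on the past and on the future respectively. Hence
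\begin{equation}\label{e:cross}
|\cE(H_s,G_s)|\le\frac12\,\E\int|\phi_s'|\,d\pi_s .
\end{equation}
Now consider $\int\phi_s^2\,d\pi_s$. It does not increase at jumps, by Jensen's inequality, and between jumps its derivative is $-2\nu\int(\phi_s')^2d\pi_s$. Therefore, for every realisation,
\[
2\nu\int_0^t\!\!\int(\phi'_s)^2\,d\pi_s\,ds\le\int\phi_0^2\,d\pi_0\lesssim_{H,G}1 .
\]
By \eqref{e:Mprime}, \eqref{e:cross} and the Cauchy--Schwarz inequality, $|\mathcal M'(\nu)|\lesssim\sqrt{t/\nu}$. Integrating in $\nu$ completes the proof.
\end{proof}

\subsection{Convergence of the mixture to the Burgers equation}

Let $\ell=4^{-j}$, $\delta=\delta_j$ and $R=\ell^{0.9}$. By \eqref{e:delta}, $\delta\ge\ell^{1.6}$. The mean growth in one jump is
\[
g(u_0)=\E[\mathfrak h_\delta(0)-\mathfrak h_0(0)\,|\,u_0].
\]
It is the weak limit in $L^2(\gamma)$ of the corresponding functions $g^n$ for $\sh^n$. By \eqref{e:response}, $|D_xg^n|\le\E[\qP(|\bar X^0|\ge|x|)\,|\,u_0]$. Proposition~\ref{pr:tails}, applied at the admissible scale $\ell L_n$, bounds both the first and the second moment of this quantity by $C(1+|x|/\ell)^{-100}$. Let $\cF_s$ be generated by the restriction of $u$ to $[-s,s]$. The Gaussian Poincar\'e inequality then gives
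\begin{equation}\label{e:g}
\var g\lesssim\ell,\qquad\|g-V\|_2\lesssim\ell^5,\qquad\text{where }V=\E[g|\cF_R].
\end{equation}
Moreover, $2\,\E[u(\varphi)g]=\langle\varphi,e\rangle$ for a function $e$ with $|e(x)|\lesssim(1+|x|/\ell)^{-100}$.

Let $\bar u_s=u(\one_{[-s,s]})/2s$, and expand $\E[V|\bar u_R]=\sum_kc_k\bar u_R^{\diamond k}$ in Wick powers. The reflection $h(x)\mapsto h(-x)$ preserves $V$ and changes the sign of $\bar u_R$, so only even $k$ occur. For $s\ge R$, conditioning on $\bar u_s$ turns $\bar u_R^{\diamond k}$ into $\bar u_s^{\diamond k}$. Consequently
\begin{equation}\label{e:ensembles}
\E[V|\bar u_s]=c_0+c_2\,\bar u_s^{\diamond2}+W_s,\qquad\|W_s\|_2\lesssim\sqrt\ell\,(R/s)^2,\qquad\E[W_s|\bar u_{2s}]=W_{2s}.
\end{equation}
We choose the jump rate $\omega=(\delta+|c_2|)^{-1}\le\ell^{-1.6}$. Along a subsequence of $j\to\infty$,
\begin{equation}\label{e:ab}
\omega\delta\to\alpha,\qquad\omega c_2\to\beta,\qquad\alpha+|\beta|=1 .
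\end{equation}

\begin{prop}\label{pr:burgers}
For fixed $\nu>0$, the process $z^\nu$ converges in law along this subsequence to $\pa_xQ^{\nu,\beta}B$.
\end{prop}

\begin{proof}
Write $z=z^\nu$ and fix a Schwartz function $\varphi$. Constants may depend on $\varphi$, on $\nu$ and on the time horizon. We have
\[
z_t(\varphi)=z_0(\varphi)+\nu\int_0^tz_r(\varphi'')\,dr+\mathcal A_t(\varphi)+M_t(\varphi),
\]
where $M(\varphi)$ is a Brownian motion with variance $\nu t\|\varphi'\|_{L^2}^2$ and $\mathcal A$ is the sum of the jumps. The reversed process has generator $\nu\mathcal S+\omega(P_\delta^*-1)$. It therefore has the same decomposition, with the same jumps reversed. By Theorem~\ref{th:GP}, it remains to control $\mathcal A$.

For a function $W$ of $u$, let $\tau_xW$ be its translate and set
\[
I_t(W)=\int_0^t\!\!\int\varphi'(x)\,\tau_xW(z_r)\,dx\,dr .
\]
Then $\mathcal A(\varphi)+\omega I(g)$ is a martingale with variance $\omega t\,\E(u_\delta(\varphi)-u_0(\varphi))^2$. By stationarity,
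\begin{align*}
\E\big(u_\delta(\varphi)-u_0(\varphi)\big)^2&=-2\,\E\big[u_0(\varphi)\big(u_\delta(\varphi)-u_0(\varphi)\big)\big]\\
&=\iint\varphi'(x)\varphi(x+y)\,e(y)\,dx\,dy\lesssim\int|y\,e(y)|\,dy\lesssim\ell^2,
\end{align*}
where we used $\int\varphi'\varphi=0$. As $\omega\ell^2\to0$, this martingale vanishes in the limit.

Suppose that $W$ is $\cF_s$-measurable and that $\E[W|\bar u_s]=0$. The Gaussian Poincar\'e inequality, conditionally on $\bar u_s$ and on $u$ outside $[-s,s]$, followed by the Poincar\'e inequality on $[-s,s]$, gives
\[
|\E[WG]|\lesssim s\,\|W\|_2\Big(\E\int_{-s}^s(\pa_xD_xG)^2dx\Big)^{1/2}.
\]
Integrating the translates of this bound against $\varphi'$, we find
\[
\Big|\E\Big[G\int\varphi'(x)\,\tau_xW\,dx\Big]\Big|\lesssim s^{3/2}\|W\|_2\,\cE(G,G)^{1/2}.
\]
The Dirichlet form of \eqref{e:mix} dominates $\nu\cE$, so the Kipnis--Varadhan inequality \eqref{e:KV} yields
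\begin{equation}\label{e:BG}
\Big\|\sup_{r\le t}|I_r(W)|\Big\|_2\lesssim\sqrt t\,s^{3/2}\|W\|_2 .
\end{equation}

Choose $k_*$ with $2^{k_*}R\in[1,2)$. By \eqref{e:ensembles},
\[
g-c_0-c_2\bar u_R^{\diamond2}=(g-V)+\big(V-\E[V|\bar u_R]\big)+\sum_{0\le k<k_*}\big(W_{2^kR}-W_{2^{k+1}R}\big)+W_{2^{k_*}R}.
\]
We bound the first and the last term by their $L^2$ norms, and the others by \eqref{e:BG}. Constants do not contribute to $I$, so this gives
\[
\omega\,\Big\|\sup_{r\le t}\big|I_r(g)-c_2I_r(\bar u_R^2)\big|\Big\|_2\lesssim\omega R^{3/2}\sqrt\ell\le\ell^{1/4}\to0 .
\]
Since $\|\bar u_s^{\diamond2}\|_2\lesssim1/s$, a dyadic sum of \eqref{e:BG} also gives
\begin{equation}\label{e:energy}
\|I_t(\bar u_R^2)-I_t(\bar u_s^2)\|_2^2\lesssim ts\qquad\text{for }s\ge R .
\end{equation}
Together with the static bound $\|I_t(\bar u_s^2)\|_2^2\lesssim t^2/s$ and the choice $s=\max(R,\sqrt t)$, this shows that $\|I_t(\bar u_R^2)\|_2^2\lesssim t^{3/2}$.

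By the criteria of Kolmogorov and Mitoma, $(z,\mathcal A)$ is therefore tight. Its limit points are continuous, and in the limit $\mathcal A(\varphi)$ has zero quadratic variation. By \eqref{e:ab} and \eqref{e:energy}, they satisfy $\mathcal A_t(\varphi)=-\beta\lim_{s\to0}I_t(\bar u_s^2)$. All the conditions of Theorem~\ref{th:GP} are thus verified.
\end{proof}

\subsection{Proof of Theorem~\ref{th:rigid}}

We have $\E H(z_0^0)G(z_t^0)=\E\langle H,P_{N\delta}G\rangle$, where $N$ is Poisson with mean $\omega t$. By \eqref{e:ab}, $N\delta\to\alpha t$ in probability. Since $u$ has continuous paths, Propositions~\ref{pr:visc} and~\ref{pr:burgers} give
\[
\big|\langle H,P_{\alpha t}G\rangle-\E\big[H(B')\,G(\pa_xQ^{\nu,\beta}_tB)\big]\big|\lesssim_{H,G}\sqrt{\nu t}
\]
for every $\nu>0$. Letting $\nu\to0$ and using (Q3), we see that $P_{\alpha t}$ is the transition operator of $\pa_xQ^{0,\beta}_t$. If $\alpha$ were $0$, then $|\beta|=1$ and this operator would be the identity, contrary to (Q4). So $\alpha>0$. With $b=\beta/\alpha$, Lemma~\ref{le:markov} shows that $u$ has the law of $\pa_xQ^{0,b}B$.

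It remains to recover the height. The field $J=\mathfrak h_t-\mathfrak h_0$ is stationary, and its covariance tends to $0$ by Proposition~\ref{pr:tails}. Therefore
\[
\mathfrak h_t(0)-\E\mathfrak h_t(0)=\lim_{R\to\infty}\frac1R\int_0^R\big(J(0)-J(x)\big)\,dx
\]
in probability, and the right hand side is a function of $(u_0,u_t)$. By (Q4), the same formula holds for $Q^{0,b}B$. The two fields thus have the same law up to a deterministic function of time, which is continuous because both fields are. \qed

\appendix

\section{The limiting flows}

For $\nu>0$ and $b\ne0$, $Q^{\nu,b}f$ is the Hopf--Cole solution to \eqref{e:KPZ}. That is, it equals $\frac\nu b\log Z$, where $\pa_tZ=\nu\pa_x^2Z+b\nu^{-1/2}Z\xi$ and $Z_0=e^{bf/\nu}$. For $b=0$, it is the solution to the linear equation. The flow $Q^{0,b}$ is given by \eqref{e:FP} for $b>0$, by $Q^{0,b}f=-Q^{0,-b}(-f)$ for $b<0$, and is the identity for $b=0$. All these flows are monotone, Markov and translation invariant. We use the following known facts.

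\begin{itemize}
\item[(Q1)] If $f_n\to f$ tamely, then $Qf_n\to Qf$ in law in $\cC(\R_+\times\R)$. This follows from the bounds on the Green's function in \cite{AJRS} for $\nu>0$, and from \cite[Cor.~10.7]{DOV} for $\nu=0$. For $\nu>0$ and $g\in\cC_c^\infty$, the solution on a torus converges in law to $Qg$ as the length of the torus tends to infinity, as one sees from the mild formulation.

\item[(Q2)] By shear invariance, $Q^{\nu,b}_t(x\mapsto\kappa x)(0)$ has the law of $Q_t^{\nu,b}0(0)+b\kappa^2t$.

\item[(Q3)] Let $f$ be continuous with at most linear growth, and let $t>0$. The law of $Q^{\nu,b}_tf$ is continuous in $(\nu,b)\in(0,\infty)\times\R$. As $\nu\to0$, it converges to that of $Q_t^{0,b}f$, locally uniformly in space, after subtraction of constants that do not depend on $f$ \cite[Thm~1.8]{Wu}.

\item[(Q4)] For $b,t>0$, the variable $Q_t^{0,b}0(0)$ is a positive multiple of $t^{1/3}\chi$ in law \cite{MQR}. For $b\neq0$ and $t>0$, the field $Q_t^{0,b}B-B$ is stationary, with an integrable and non-degenerate one-point law \cite{MQR}. It is ergodic, because the directed landscape is mixing under spatial shifts \cite[App.~B]{BSS}. In particular, it is not constant in space.
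\end{itemize}

The following is the main theorem of Hairer and Xu \cite[Thm~1.5]{HX}, with one additional parameter.

\begin{thm}\label{th:HX}
Let $\eps_n\to0$ and $\theta_n\to\theta\in[0,\infty)$, and let $g$ be smooth on the unit torus. Let $h_n$ solve \eqref{e:model} with $\eps=\eps_n$ and with $\theta_nF$ in place of $F$, on the torus of length $1/\eps_n$, starting from $\eps_n^{-1/2}g(\eps_n\cdot)$. There are constants $C_n$ such that $\eps_n^{1/2}h_n(t/\eps_n^2,x/\eps_n)-C_nt$ converges in law, uniformly on bounded time intervals, to the solution to \eqref{e:KPZ} on the unit torus with $\nu=1$, $b=\theta a$ and initial condition $g$.
\end{thm}

In \cite{HX} this is stated for $\theta_n\equiv1$, but the parameter requires no new estimate. The models of \cite[Sec.~3.2]{HX} are built from $F/a$. They do not depend on $\theta_n$, so their convergence \cite[Thm~5.2]{HX} is unaffected. The parameter only multiplies the nonlinear terms in the fixed point problem of \cite[Thm~3.7]{HX}. The contraction bounds there are uniform for bounded $\theta_n$, and the solution depends continuously on $\theta_n$.

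Next, we state the uniqueness of energy solutions \cite[Thm~2.4 and Rem.~2.7]{GP}.

\begin{thm}\label{th:GP}
Let $\nu>0$, and let $(z,\mathcal A)$ be a continuous process with values in the tempered distributions such that $z_t$ has law $\gamma$ for every $t$. Suppose that for every Schwartz function $\varphi$:
\begin{enumerate}
\item $z_t(\varphi)-z_0(\varphi)-\nu\int_0^tz_r(\varphi'')\,dr-\mathcal A_t(\varphi)$ is a martingale with quadratic variation $\nu t\|\varphi'\|_{L^2}^2$;
\item for every $t_0$, the same holds for $(z_{t_0-t},\mathcal A_{t_0-t}-\mathcal A_{t_0})$ in its own filtration;
\item $\mathcal A(\varphi)$ has zero quadratic variation, and
\[
\mathcal A_t(\varphi)=-\beta\lim_{s\to0}\int_0^t\!\!\int\varphi'(x)\Big(\frac1{2s}z_r(\one_{[x-s,x+s]})\Big)^2dx\,dr .
\]
\end{enumerate}
Then $z$ has the law of $\pa_xQ^{\nu,\beta}B$.
\end{thm}

Finally, for a stationary Markov process $z$ with generator $\mathcal G$, not necessarily reversible, the Kipnis--Varadhan inequality \cite[Lem.~2.4]{KLO} reads
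\begin{equation}\label{e:KV}
\E\sup_{r\le t}\Big|\int_0^rW(z_s)\,ds\Big|^2\le24\,t\,\sup_G\frac{\langle W,G\rangle^2}{\langle G,-\mathcal GG\rangle}.
\end{equation}

\end{document}
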